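\documentclass{article}
\usepackage[a4paper, total={6in, 8.6in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\T}{^\top}
\DeclareMathOperator{\Search}{Search}
\DeclareMathOperator{\off}{off}

\begin{document}
\title{Lower Bounds for R(CP) and Dag-Like Branch-and-Bound with General Disjunctions via Random Restrictions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
A branch-and-bound algorithm that reuses solved subproblems produces a directed acyclic graph instead of a tree. With general disjunctions, the resulting proof system contains Kraj\'i\v{c}ek's R(CP), that is, resolution over integer linear inequalities. No super-polynomial lower bound has been known for R(CP), even with unary coefficients. We prove two such bounds. First, we give explicit CNFs of constant width in $N$ variables that, for every constant $c\ge1$, require size $2^{N^{\Omega(1/c)}}$ when coefficients are bounded by $N^c$. The same formulas require size $N^{\Omega(\log N/\log\log N)}$ in R(CP) with unary coefficients. Second, we give explicit integer programs of encoding length $L$ that require size $2^{L^{\Omega(1)}}$ with no restriction on the coefficients. Neither bound restricts the depth of the proof or the number of inequalities per line. The main ingredient is a structure lemma for polytopes: except with exponentially small probability, a random point of the Boolean cube either clearly violates an inequality, or all nearly tight inequalities are close to the span of a few of them.
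\end{abstract}

\section{Introduction}

Branch-and-bound with general disjunctions, also called Stabbing Planes~\cite{SP}, shows that a polytope has no integer point by splitting it recursively along disjunctions $\alpha\T\xi\le\delta\,\lor\,\alpha\T\xi\ge\delta+1$ with integral $\alpha$ and $\delta$. Gl\"aser and Pfetsch~\cite{GP} answered a question of Dadush and Tiwari~\cite{DT} by proving a bound of the form $2^{L^{\Omega(1)}}$ on the size of such trees, where $L$ is the encoding length of the program.

A tree never uses a solved subproblem twice. Solvers with conflict analysis do: they record that a set of branching decisions is infeasible, and later prune any node that implies these decisions. The proof is then a directed acyclic graph (dag). Read from the leaves upwards, it derives disjunctions of linear inequalities, as in the system R(CP) that Kraj\'i\v{c}ek introduced in 1998~\cite{Kra98}. Stabbing Planes is the tree-like fragment of R(CP)~\cite{SP}.

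Lower bounds for R(CP) are a well-known open problem in proof complexity, see \cite[\S22.2]{Kra19} and \cite[Open Problem~2]{dRGR}. Hirsch and Sluch~\cite{HS} still list it as open in November 2026. To our knowledge this includes the version R(CP$^*$), in which coefficients are written in unary. We prove that R(CP$^*$) is not polynomially bounded, and that refutations with coefficients of polynomial magnitude can require size $2^{N^{\Omega(1)}}$. For compact programs with general integer variables we obtain $2^{L^{\Omega(1)}}$ for arbitrary coefficients. Thus the question of Dadush and Tiwari has the same answer for dags as for trees.

One case is not settled here, namely CNFs together with arbitrary coefficients. Our second result uses variables of exponential range. We also make no attempt to optimize exponents, and ours are much smaller than the one in~\cite{GP}.
\smallskip

Earlier bounds restrict the shape of the proof. Pudl\'ak's bound for cutting planes~\cite{Pud} concerns one inequality per line. Kraj\'i\v{c}ek~\cite{Kra98} obtained $2^{N^{\Omega(1)}}/W^{O(k\log^2N)}$ for R(CP) proofs with at most $k$ inequalities per line and coefficients at most $W$. This says nothing once $k\ge N$. Kojevnikov~\cite{Koj} removed the dependence on $W$ for tree-like proofs. For trees of any width, Fleming et al.~\cite{FGI} treated quasi-polynomial coefficients, and~\cite{GP} removed that restriction. For disjunctions of linear \emph{equations}, Part and Tzameret~\cite{PT} proved a dag-like bound over $\mathbb Q$ for an instance that is already infeasible as a linear program. Recently Braun~\cite{Braun} and Pang~\cite{Pang} proved exponential bounds for CNFs over fixed prime fields. They reduce to polynomial calculus degree, which does not bound R(CP$^*$) size, as the pigeonhole principle shows.

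The bounds for inequalities listed above rest on monotone interpolation. An inequality can express a conjunction of literals, so R(CP$^*$) contains Res(2), for which monotone feasible interpolation fails~\cite{ABE}. Our strategy is to simplify the proof first. We hide a small instance at a random place inside a large one and fix the remaining variables at random. Afterwards, each polytope of the proof can be replaced by a short communication protocol, however many facets it has. The result is a dag-like protocol for the small instance, to which a theorem of Garg, G\"o\"os, Kamath and Sokolov~\cite{GGKS} applies.

Section~\ref{sec:prelim} defines the proof systems and the instances. Section~\ref{sec:results} states the theorems and the lemmas behind them, and Section~\ref{sec:proofs} contains the proofs.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$, and $\log$ has base $2$. All size parameters are assumed to be sufficiently large. An \emph{inequality} has the form $f(\xi)\le0$ for an affine function $f$ with integral coefficients, and we identify it with $f$. A CNF is identified with the usual system consisting of one inequality per clause and the bounds $0\le\xi_i\le1$.

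\paragraph{Branch-and-Bound Dags}
Let $P$ be a system of inequalities in $N$ variables. A \emph{branch-and-bound dag} for $P$ is a rooted dag in which each node $v$ carries a finite set $\Gamma_v$ of inequalities, subject to the following conditions.
\begin{enumerate}
\item The root carries the empty set.
\item An inner node $v$ has a disjunction $\alpha\T\xi\le\delta\lor\alpha\T\xi\ge\delta+1$ with $\alpha\in\Z^N$, $\delta\in\Z$, and two children $v_\le$, $v_\ge$, which may coincide. Every real solution of $P\cup\Gamma_v$ with $\alpha\T\xi\le\delta$ satisfies $\Gamma_{v_\le}$. Every one with $\alpha\T\xi\ge\delta+1$ satisfies $\Gamma_{v_\ge}$.
\item For a leaf $v$, the system $P\cup\Gamma_v$ has no real solution.
\end{enumerate}
The \emph{size} is the number of nodes plus the number of distinct inequalities in $\bigcup_v\Gamma_v$. The \emph{weight} is the largest absolute value of a coefficient of a variable in these inequalities. The Farkas multipliers that certify conditions 2 and 3 are not restricted. Branch-and-bound trees are the special case in which $\Gamma_v$ consists of the branching decisions above $v$.

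\paragraph{The Proof System R(CP)}
A line of R(CP), also written Res(CP), is a disjunction of inequalities. The initial lines are the inequalities of $P$ (or the clauses of a CNF) and the disjunctions $\alpha\T\xi\le\delta\lor\alpha\T\xi\ge\delta+1$. One may add disjuncts, delete false constant disjuncts, and infer $A\lor A'\lor I''$ from $A\lor I$ and $A'\lor I'$ if $I''$ follows from $I$ and $I'$ by a non-negative combination or by division with rounding. A refutation ends with the empty line.

A refutation yields a branch-and-bound dag of linear size with the same coefficients. Take one node per line, carrying the integer negations of its disjuncts. Initial lines become leaves. For the first two rules, both children are the premise. For the last rule, branch on $I$ and then on $I'$. If one of them fails, continue at the corresponding premise. If both hold, they contradict the negation of $I''$ over the reals. It therefore suffices to prove lower bounds for branch-and-bound dags.

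\paragraph{Triangle-Dags}
Let $X,Y$ be finite sets. A \emph{triangle} is a set $\{(x,y)\in X\times Y: a(x)<b(y)\}$ for real functions $a,b$. Rectangles $X'\times Y'$ are triangles, and so is the intersection of a triangle with a rectangle. A \emph{triangle-dag} for a search problem on $X\times Y$ is a rooted dag of out-degree at most two with a triangle at each node. The root has $X\times Y$, the triangle of an inner node is covered by those of its children, and each leaf has an answer that is correct on its whole triangle. This is the communication counterpart of monotone real circuits.

\begin{theorem}[Garg, G\"o\"os, Kamath and Sokolov~\cite{GGKS}]\label{thm:GGKS}
There is a constant $c_0$ with the following property. Let $\Phi$ be an unsatisfiable CNF in $r$ variables that requires resolution width $k$, and let $\mu=r^{c_0}$. Given $p\in[\mu]^r$ and $b\in\{0,1\}^{[r]\times[\mu]}$, consider the problem of finding a clause of $\Phi$ that is falsified by $(b_{1,p_1},\dots,b_{r,p_r})$. Every triangle-dag for this problem has $r^{\Omega(k)}$ nodes.
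\end{theorem}

Let $H$ be a graph in which one vertex $u^*$ has \emph{charge} $1$ and all others have charge $0$. An \emph{input} $z=(x,y)$ assigns bits $x_e,y_e$ to each edge $e$. It \emph{satisfies} a vertex $u$ if $\sum_{e\ni u}x_ey_e$ equals the charge of $u$ modulo $2$, and \emph{violates} $u$ otherwise. Every input violates some vertex, and $\Search(H)$ is the problem of finding one. The next lemma follows from Theorem~\ref{thm:GGKS} by a variant of a reduction in~\cite{GKRS}.

\begin{lemma}\label{lem:H}
There are a constant $\kappa\in(0,1]$ and, for infinitely many $\ell$, an explicit simple graph $H$ with $\ell$ vertices and degrees at most $3$, such that every triangle-dag for $\Search(H)$ has at least $2^{\ell^\kappa}$ nodes.
\end{lemma}

From now on, $H$, $\ell$ and $\kappa$ are as in this lemma.

\paragraph{The Hard Instances}
Let $n=\ell^3$. The multigraph $G$ has the vertices $(i,j)\in[n]^2$ with $i\ne j$. Those with first entry $i$, ordered by $j$, form \emph{row} $i$, and $o_i$ denotes the first vertex of this row. Consecutive vertices of a row are joined by three parallel edges, and $(i,j)$ is joined to $(j,i)$ by one edge. One fixed vertex has charge $1$ and the others have charge $0$.

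Each edge has four Boolean variables $\alpha,\beta,\gamma,\delta$ and the \emph{value} $\alpha\beta+\gamma+\delta \bmod 2$. The CNF $\Psi$ states, for each vertex, that the values of the incident edges sum to its charge modulo $2$. It has width at most $28$. We call its variables $t_1,\dots,t_\nu$, where $\nu=\Theta(\ell^6)$. Every assignment violates an odd number of vertices. Since $G$ is connected and both values of an edge arise equally often, every odd set of vertices is the violated set of the same number of assignments.

Both hard instances give each $t_j$ several copies and let further variables select a copy. This device is familiar from relativized and lifted formulas~\cite{DR,BHP}.

The CNF $F_\ell$ has variables $w_{j,k}$ for $j\in[\nu]$, $k\in[m]$, where $m=\nu^{99}$, and variables $s_{j,k}$ for $j\in[\nu]$, $k\in[m-1]$. Put $s_{j,0}=0$ and $s_{j,m}=1$, and call $(j,k)$ \emph{selected} if $s_{j,k-1}=0$ and $s_{j,k}=1$. For each clause $C(t_{j_1},\dots,t_{j_q})$ of $\Psi$ and all $k_1,\dots,k_q\in[m]$, the formula $F_\ell$ contains the clause
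\[
(j_1,k_1),\dots,(j_q,k_q)\text{ are all selected}\ \longrightarrow\ C(w_{j_1,k_1},\dots,w_{j_q,k_q}).
\]
Each $j$ has a selected copy, so $F_\ell$ is unsatisfiable. It has width at most $84$ and $N=\nu(2m-1)=\ell^{O(1)}$ variables.

The integer program $P_\ell$ has variables $s_j\in[0,1]$ and $w_{j,0},w_{j,1}\in[0,2^\ell]$ for $j\in[\nu]$. Put $\off_{j,0}=s_j$ and $\off_{j,1}=1-s_j$. The constraints are $w_{j,k}\le1+2^\ell\off_{j,k}$ for all $j,k$, and
\begin{equation}\label{eq:ILP}
\sum_{t_j\in C}\big(w_{j,k_j}+2^\ell\off_{j,k_j}\big)+\sum_{\lnot t_j\in C}\big(1-w_{j,k_j}+2^\ell\off_{j,k_j}\big)\ \ge\ 1
\end{equation}
for each clause $C$ of $\Psi$ and each choice of $k_j\in\{0,1\}$ for its variables. An integer solution would give a solution $t_j=w_{j,s_j}$ of $\Psi$, so there is none. The encoding length of $P_\ell$ is $\ell^{O(1)}$.

\section{Results}\label{sec:results}

Our main result is a trade-off between size and weight.

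\begin{theorem}\label{thm:CNF}
There is a constant $\epsilon>0$ such that the following holds for all large $\ell$ and all $c\ge1$. If the $N$-variable CNF $F_\ell$ has a branch-and-bound dag of size $S$ and weight at most $N^c$, then
\[
\log S\ \ge\ N^{\epsilon/c}-(c+2)\log N .
\]
\end{theorem}

For constant $c$ this gives $S\ge2^{N^{\Omega(1/c)}}$. The theorem also allows $c$ to grow. If size and weight are both at most $N^c$, then $(2c+2)\log N\ge N^{\epsilon/c}$, which forces $c=\Omega(\log N/\log\log N)$.

\begin{cor}\label{cor:unary}
Every R(CP$^*$) refutation of $F_\ell$ has size $N^{\Omega(\log N/\log\log N)}$. In particular, R(CP$^*$) is not polynomially bounded.
\end{cor}

With general integer variables, the weight plays no role.

\begin{theorem}\label{thm:ILP}
Every branch-and-bound dag for $P_\ell$, and hence every R(CP) refutation of $P_\ell$, has size $2^{L^{\Omega(1)}}$, where $L$ is the encoding length of $P_\ell$.
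\end{theorem}

\smallskip
The proof of Theorem~\ref{thm:CNF} has three ingredients. Theorem~\ref{thm:ILP} needs only the first two.

The first ingredient says what it means to simplify a dag. Consider a map $z\mapsto\xi(z)\in\Z^N$ on the inputs $z=(x,y)$ of $\Search(H)$, such that each coordinate depends only on $x$ or only on $y$. An inequality is \emph{$h$-guarded} on a set $C$ of inputs if there is a set of at most $h$ vertices of $H$, its \emph{guards}, such that $\xi(z)$ satisfies the inequality whenever $z\in C$ satisfies all guards. The \emph{cells} of a deterministic two-party protocol are the rectangles at its leaves.

\begin{lemma}[Simulation Lemma]\label{lem:sim}
Let $P$ have a branch-and-bound dag of size $S$, and let every inequality of $P$ be $h$-guarded on the set of all inputs. Suppose that every node $v$ has a protocol with at most $h$ bits, each of whose cells $C$ is of one of two kinds:
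\begin{enumerate}[label=(\alph*)]
\item \emph{outside}: some inequality of $\Gamma_v$ fails at $\xi(z)$ for all $z\in C$;
\item \emph{inside}: every inequality of $\Gamma_v$ is $h$-guarded on $C$.
\end{enumerate}
Then $\Search(H)$ has a triangle-dag with $SN2^{O(h)}$ nodes.
\end{lemma}

The second ingredient places $H$ at a random position in $G$. Choose a uniformly random injection $\varphi$ from the vertices of $H$ to $[n]$. Then choose a uniformly random assignment $\omega$ to $t_1,\dots,t_\nu$ that violates exactly the vertex $o_{\varphi(u^*)}$. The \emph{route} of an edge $uu'$ of $H$ runs from $o_{\varphi(u)}$ along its row to $(\varphi(u),\varphi(u'))$, crosses to $(\varphi(u'),\varphi(u))$, and follows that row to $o_{\varphi(u')}$. We number the edges at each vertex $u$ in advance, and the $k$-th one uses the $k$-th parallel edges in row $\varphi(u)$. Thus the routes are edge-disjoint.

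For an input $z$, obtain the assignment $t(z)$ from $\omega$ by the replacement
\[
(\alpha,\beta,\gamma,\delta)\ \longmapsto\ (\alpha+x_e,\ \beta+y_e,\ \gamma+\beta x_e,\ \delta+\alpha y_e)\pmod 2
\]
on every edge of the route of each $e$. This replacement is a bijection and adds $x_ey_e$ to the value. (Random self-reductions of this kind appear in~\cite{GoP}.) Consequently,
\begin{equation}\label{eq:viol}
t(z)\text{ violates exactly those vertices }o_{\varphi(u)}\text{ for which }z\text{ violates }u .
\end{equation}
Each $t_j(z)$ depends only on $x$ or only on $y$.

Assign each variable $t_j$, once and for all, to the row of one endpoint of its edge. If this row is $\varphi(u)$, we call $u$ the \emph{owner} of $t_j$. Then $t_j(z)$ depends only on the edges at $u$. A variable without an owner is constant. A \emph{term} is a conjunction of literals over $t_1,\dots,t_\nu$, and its owners are those of its variables.

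\emph{Querying} a vertex of $H$ reveals the at most six bits on its edges. A \emph{view} $(U,\pi)$ consists of a vertex set $U$ and answers $\pi$ to the queries at $U$ that satisfy all vertices of $U$. A term is \emph{alive} under this view if it has a \emph{witness}: an input $z$ extending $\pi$ that satisfies the owners of the term, and for which $t(z)$ satisfies the term. The term is \emph{active} if it is alive and all its owners lie in $U$. For an active term, every input extending $\pi$ is a witness.

\begin{lemma}[Switching Lemma]\label{lem:switch}
Fix an integer $d\ge1$ and an ordered list of terms with at most $\ell$ literals each, ending with the empty term. With probability at least $1-2^{-d}$ over $(\varphi,\omega)$, there is a decision tree making at most $4d$ vertex queries with the following property. At each leaf, either a queried vertex is violated, or the answers form a view under which the first alive term of the list is active.
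\end{lemma}

This is a switching lemma of the kind used for Tseitin formulas in~\cite{UF,Has}. We prove it by Razborov's encoding method~\cite{Raz}.

The third ingredient deals with the linear inequalities. Let $B=M^{1/50}$, and let $\A$ be a family of affine functions $f(\eta)=a_f\T\eta+b_f$ on $\R^M$ with arbitrary real coefficients. Put $Q_f=\{i:|a_{f,i}|>1\}$, and for a list $\LL$ of members of $\A$ put $Q(\LL)=\bigcup_{g\in\LL}Q_g$. We say that $\LL$ \emph{explains} $f$ if there is a vector $a$ in the span of $\{a_g:g\in\LL\}$ such that $|a_{f,i}-a_i|\le1/B$ for all but at most $M/B$ indices $i\notin Q(\LL)$.

\begin{lemma}[Structure Lemma]\label{lem:structure}
Let $I\ge1$ and $\Lambda\ge\log M$ be integers with $I\Lambda^5\le B$, and let $|\A|\le2^\Lambda$. For uniformly random $\eta\in\{\pm1\}^M$, with probability at least $1-2^{-I}$,
\begin{enumerate}[label=(\alph*)]
\item some $f\in\A$ has $f(\eta)>B$, or
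\item one list of length at most $I\Lambda^4$ explains every $f\in\A$ with $f(\eta)\ge-B$.
\end{enumerate}
\end{lemma}

In the application, $\eta$ gives the values of the unselected copies. The two players compute the exact values of the few linear forms in the list. They may then subtract these forms from all undecided inequalities, which shrinks almost all coefficients by the factor $B$. After $O(c)$ rounds, each undecided inequality depends on few of the $t_j$, and Lemma~\ref{lem:switch} completes the protocol.

We derive Lemma~\ref{lem:structure} from one lemma on large coefficients and one on small coefficients. Write $\eta^R$ for $\eta$ with the coordinates in $R$ negated, and $\eta^i$ if $R=\{i\}$. Call $i$ \emph{sensitive} at $\eta$ if $f(\eta^i)>7B$ for some $f\in\A$.

\begin{lemma}[Covering Lemma]\label{lem:cover}
In the setting of Lemma~\ref{lem:structure}, the following holds with probability at least $1-2^{-I}/2$. If $f(\eta)\le B$ for all $f\in\A$, then there is a list $\LL$ of length at most $32I\Lambda^2$ such that at most $2M^{2/3}$ sensitive coordinates lie outside $Q(\LL)$.
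\end{lemma}

From here on, $\|a\|=(\frac1M\sum_ia_i^2)^{1/2}$ denotes the normalized Euclidean norm on $\R^M$.

\begin{lemma}[Packing Lemma]\label{lem:pack}
Consider at most $e^B$ functions $f(\eta)=p_f(\eta)+l_f\T\eta$ on $\{\pm1\}^M$, where $l_f\in[-1,1]^M$ and $p_f$ is an arbitrary real function of at most $M^{0.7}$ coordinates. Let $K(\eta)$ be the largest number of these functions whose values at $\eta$ are within $1$ of the maximum over the family and whose vectors $l_f$ have pairwise distance at least $B^{-5}$. Then $\E\,K(\eta)\le2^{12}$ for uniformly random $\eta$.
\end{lemma}

These two lemmas can be seen as higher-order versions of the fact that polytopes with few facets have small boundary. That fact is due to Nazarov in Gaussian space (see~\cite{KOS}) and to Kane~\cite{Kane} on the cube. The first proof counts optima of random linear programs in the manner of Clarkson and Shor~\cite{CS}. The second pushes a point in the direction of a normal vector, as Nazarov does, and undoes side effects with a decoder resembling the one in~\cite{PPZ}.

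\section{Proofs}\label{sec:proofs}

\subsection{Proofs of Lemmas~\ref{lem:H} and~\ref{lem:sim}}

\begin{proof}[Proof of Lemma~\ref{lem:H}]
Let $\Phi$ be an unsatisfiable Tseitin system on an explicit cubic expander with $r$ edges. Its equations over $\mathbb F_2$ have three variables each and sum to $0=1$. As a CNF it requires resolution width $\Omega(r)$~\cite{BW}. We reduce the problem of Theorem~\ref{thm:GGKS} to $\Search(H)$.

Consider all equations $E$ that arise from an equation of $\Phi$ by replacing each variable $i$ with some $b_{i,k}$. Write $E$ as $\sum_jm_{E,j}b_j=0$, where $j$ ranges over $\{0\}\cup([r]\times[\mu])$ and $b_0=1$. Let $\lambda_E=1$ if all three replacements agree with the pointers $p$, and $\lambda_E=0$ otherwise. Then $\sum_E\lambda_Em_{E,j}$ is $1$ for $j=0$ and $0$ for all other $j$.

Order the equations and the indices. For each pair $(E,j)$, the graph $H$ has a row vertex and a column vertex. Its edges, and their bits $(x_e,y_e)$, are as follows.
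\begin{itemize}
\item The two vertices of $(E,j)$ are joined by an edge with bits $(\lambda_Em_{E,j},\,b_j)$.
\item The row vertices of $E$ form a path. The edge after position $j$ has bits $(\lambda_E,\,\sum_{j'\le j}m_{E,j'}b_{j'})$.
\item The column vertices of $j$ form a path. The edge after position $E$ has bits $(\sum_{E'\le E}\lambda_{E'}m_{E',j},\,b_j)$.
\end{itemize}
Let $u^*$ be the last column vertex of $j=0$. The paths carry partial sums. Hence the only violated vertices are the last row vertices of those $E$ that have $\lambda_E=1$ and fail at $b$. Given such an $E$, reading three bits of $b$ yields a falsified clause.

Since $x$ depends only on $p$ and $y$ only on $b$, preimages of triangles are triangles. So triangle-dags for $\Search(H)$ have $r^{\Omega(r)}$ nodes, while $\ell=r^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:sim}]
For an affine function $g$, the set $\{g>0\}=\{z:g(\xi(z))>0\}$ is a triangle. We create one node for every inside cell $C$ of every node $v$. All cells of the root are inside, and its protocol tree leads to them from the set of all inputs. It remains to continue below each pair $(v,C)$.

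Let $v$ be an inner node. Starting from $C$, run the protocols of both children, and let $C'$ be a resulting rectangle. If $C'$ lies in an inside cell of a child, connect it to that cell. Otherwise some $f_\le\in\Gamma_{v_\le}$ and some $f_\ge\in\Gamma_{v_\ge}$ are positive throughout $C'$. By Farkas' lemma, there is a non-negative combination $g_\le$ of at most $N+1$ members of $P\cup\Gamma_v$ that is positive wherever $\alpha\T\xi\le\delta$ and $f_\le(\xi)>0$. Choose $g_\ge$ in the same way for the other side. Since $\xi(z)$ is integral, $C'$ is covered by the triangles $C'\cap\{g_\le>0\}$ and $C'\cap\{g_\ge>0\}$. If $v$ is a leaf, some such combination $g$ is positive everywhere, so $C=C\cap\{g>0\}$.

We are left with triangles $C'\cap\{g>0\}$, where $C'\subseteq C$ is a rectangle. Where $g$ is positive, its first summand or the sum of the others is positive. So $O(N)$ nodes lead to triangles $C'\cap\{f>0\}$ with $f\in P\cup\Gamma_v$. Every input in such a triangle violates a guard of $f$, which we find by reading at most $6h$ bits. Each of the at most $S2^h$ pairs $(v,C)$ thus contributes $N2^{O(h)}$ nodes.
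\end{proof}

\subsection{Proof of Lemma~\ref{lem:switch}}

\begin{proof}
The tree starts with the empty view $(U_0,\pi_0)$. In stage $i$, let $\tau_i$ be the first term alive under $(U_{i-1},\pi_{i-1})$. If it is active, stop. Otherwise let $A_i\neq\emptyset$ be the set of its owners outside $U_{i-1}$, and fix a witness $z_i$. Query all vertices of $A_i$ and all their neighbors. Stop if one is violated, and otherwise continue with the enlarged view $(U_i,\pi_i)$.

Suppose that some path makes more than $4d$ queries, in stages $1,\dots,q$. Then $A=A_1\cup\dots\cup A_q$ has $a>d$ elements. Because neighbors are queried, no edge meets two different sets $A_i$. Let $z^*$ agree with $z_i$ on the edges meeting $A_i$, for each $i$, and be zero elsewhere. Then $z^*$ satisfies all vertices in $A$.

We encode $(\varphi,\omega)$ by the assignment $t(z^*)$, the restriction of $\varphi$ to the vertices outside $A$, and the following advice:
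\begin{itemize}
\item the sets $A_1,\dots,A_q$, with at most $(2\ell)^a$ possibilities;
\item for each $u\in A_i$, the position in $\tau_i$ of a literal owned by $u$, with at most $\ell^a$ possibilities;
\item the input $z^*$ and the answers along the path, with at most $64^{5a}$ possibilities.
\end{itemize}

To decode, suppose that $\varphi$ is known outside $A_i\cup\dots\cup A_q$. Let $z'$ agree with $\pi_{i-1}$ on the edges meeting $U_{i-1}$ and with $z^*$ elsewhere. The witnesses $z_i,\dots,z_q$ extend $\pi_{i-1}$, so $z'$ and $z^*$ agree on all edges meeting $A_i\cup\dots\cup A_q$. Hence we know the route of every edge on which they differ, and can compute $t(z')$ from $t(z^*)$.

The input $z'$ agrees with $z_i$ on all edges meeting $U_{i-1}\cup A_i$, so it is a witness for $\tau_i$. It is not a witness for any earlier term, as these are not alive. By~\eqref{eq:viol}, $z'$ is a witness for a term exactly if $t(z')$ satisfies the term and violates no vertex in the rows assigned to its variables. This can be tested without knowing $\varphi$. We thus find $\tau_i$, and the advice reveals $\varphi$ on $A_i$. At the end, $\varphi$, $z^*$ and $t(z^*)$ determine $\omega$.

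The advice and the restriction of $\varphi$ determine which vertices $t(z^*)$ violates. So there are as many choices for $t(z^*)$ as there are for $\omega$ given $\varphi$. Omitting $a$ values of $\varphi$ reduces the number of injections by a factor of at least $(n-\ell)^a$. Since $n=\ell^3$, the failure probability is at most
\[
\sum_{a>d}\Big(\frac{2^{31}\ell^2}{n-\ell}\Big)^a\le\sum_{a>d}2^{-a}=2^{-d}.\qedhere
\]
\end{proof}

\subsection{Proofs of Lemmas~\ref{lem:cover}, \ref{lem:pack} and~\ref{lem:structure}}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
By symmetry, it suffices to treat the sensitive coordinates with $\eta_i=-1$. We cover all but $M^{2/3}$ of them by $16I\Lambda^2$ sets $Q_f$, with failure probability at most $2^{-I}/4$.

Let $\Pi=\{x\in[-1,1]^M: f(x)\le\theta_f\text{ for all }f\in\A\}$. Here the numbers $\theta_f\in(5B-1,5B)$ are generic, so that at most $d$ constraints $f(x)\le\theta_f$ are tight at any point of a $d$-dimensional face of the cube. Fix $c\in[1,\frac32]^M$ such that $c\T x$ takes distinct values on the vertices of $\Pi$. For every face of the cube that meets $\Pi$, the function $c\T x$ has a unique maximizer on the intersection. We call it the \emph{optimum} of the face. A face is \emph{critical} if its optimum lies in its relative interior. Let $n_d(\eta)$ be the number of critical $d$-dimensional faces containing $\eta$.

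\smallskip\noindent\emph{Step 1: there are few critical faces.}
Consider a critical face with optimum $x$ and set $T$ of free coordinates, where $d=|T|\le B$. By linear programming duality, there are multipliers $\lambda_f\ge0$ on the constraints tight at $x$ such that $r=c-\sum_f\lambda_fa_f$ vanishes on $T$. We may assume that the vectors $a_f$ with $\lambda_f>0$ are linearly independent on $T$. Then $r$ is determined by $T$ and the support of $\lambda$. Hence at most $(M+1)^B(2^\Lambda+1)^B\le2^{4B^2}$ vectors $r$ occur.

Call $\eta$ \emph{typical} if, for each of these vectors, $r_i\eta_i\ge0$ holds for at least $M/2-M^{0.55}$ indices $i$. By Hoeffding's inequality, $\eta$ is atypical with probability at most $2^{4B^2}e^{-2B^5}\le2^{-8I}$.

Choose a random face by leaving each coordinate free with probability $p=M^{-0.55}$, and fixing it to a uniform sign otherwise. Suppose that the critical face above has a typical vertex $\eta$. Consider the event that the random face contains it, and that all additional free coordinates have $r_i\eta_i\ge0$. In this event, every $y\in\Pi$ on the random face satisfies
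\[
c\T(y-x)=r\T(y-x)+\sum_f\lambda_f\big(f(y)-f(x)\big)\le0 .
\]
So $x$ is the optimum of the random face. The probability of the event is $p^d$ times a factor for each $i\notin T$, which is $(1+p)/2$ if $r_i\eta_i\ge0$ and $(1-p)/2$ otherwise. It is therefore at least
\[
p^d\,2^{d-M}(1-p^2)^{M/2}(1-p)^{2M^{0.55}+d}\ \ge\ p^d\,2^{d-M}/10 .
\]
Distinct critical faces have distinct optima, so these events are disjoint. Since a $d$-dimensional face has $2^d$ vertices, we obtain
\begin{equation}\label{eq:few}
\E\big[\mathbf 1[\eta\text{ typical}]\cdot n_d(\eta)\big]\le10\,p^{-d}\qquad(d\le B).
\end{equation}

\noindent\emph{Step 2: if greedy covering fails, there are many critical faces.}
Let $f(\eta)\le B$ for all $f$, and put $k=2I\Lambda\le B$. Let $V$ be the set of sensitive coordinates with $\eta_i=-1$. While $|V|>M^{2/3}$ and some $Q_f$ contains more than $|V|/(8k)$ elements of $V$, add $f$ to the list and remove $Q_f$ from $V$. This takes at most $8k\ln M\le16I\Lambda^2$ steps. Call $\eta$ \emph{bad} if the process ends with $|V|>M^{2/3}$.

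Let $\eta$ be bad. For $i\in V$, fix $f_i$ with $f_i(\eta^i)>7B$, and note that $i\in Q_{f_i}$. Draw $k$ independent uniform samples from $V$. Discard a sample $i$ if another sample lies in $Q_{f_i}$, which has probability at most $1/8$. By Markov's inequality, at least $k/2$ samples remain with probability at least $3/4$. The probability that some $Q_f$ contains $\Lambda$ samples is at most $2^\Lambda8^{-\Lambda}$. So with probability at least $1/2$, the remaining samples form a set $T$ with
\[
|T|\ge I\Lambda,\qquad Q_{f_i}\cap T=\{i\}\ \text{ for all }i\in T,\qquad |Q_f\cap T|\le\Lambda\ \text{ for all }f\in\A .
\]
Let $x$ be the optimum of the face through $\eta$ with free coordinates $T$. It exists because $\eta\in\Pi$. No $i\in T$ has $x_i=1$, since otherwise $f_i(x)\ge f_i(\eta^i)-2|T|>5B$. Thus the face through $\eta$ with free coordinates $T'=\{i\in T:x_i>-1\}$ is critical.

We claim that $|T'|\ge I$. By duality, there are $\lambda_f\ge0$ on the at most $|T'|$ constraints tight at $x$, such that $\sum_f\lambda_fa_{f,i}\ge c_i$ for $i\in T$, with equality on $T'$. Therefore
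\[
(4B-1)\sum_f\lambda_f\le\sum_f\lambda_f\big(f(x)-f(\eta)\big)=\sum_{i\in T'}c_i(x_i+1)\le3B ,
\]
so $\sum_f\lambda_f<1$. As $c_i\ge1$, every $i\in T$ lies in some $Q_f$ with $\lambda_f>0$. Hence $|T|\le\Lambda|T'|$, which proves the claim.

A fixed set of $d$ coordinates is contained in the sample with probability at most $(kM^{-2/3})^d$. So every bad $\eta$ satisfies $\sum_{d=I}^kn_d(\eta)(kM^{-2/3})^d\ge1/2$. We have $kM^{-2/3}/p\le2^{-8}$. By~\eqref{eq:few}, the probability that $\eta$ is bad is at most $2^{-8I}+20\sum_{d\ge I}2^{-8d}\le2^{-I}/4$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pack}]
Put $\tau=B^{14}$, $\sigma=16\tau/M$ and $k=\lfloor M^{0.7}\rfloor$. Both $k\sigma$ and $\sigma^2BM$ tend to $0$. Let $J_f$ be a set of exactly $k$ coordinates containing those on which $p_f$ depends. Define
\[
q_f(\eta)=\frac{e^{f(\eta)/16}}{\sum_ge^{g(\eta)/16-\tau\|l_g-l_f\|^2/2}} .
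\]

\noindent\emph{Step 1: $K(\eta)\le4\sum_fq_f(\eta)$.}
Give each $g$ a mass proportional to $e^{g(\eta)/16}$, scaled so that the largest mass is $1$. Let $f_0$ be one of the $K(\eta)$ functions. Let $m_j$ be the total mass of the $g$ with $\|l_g-l_{f_0}\|\le j\rho$, where $\rho=B^{-6}/4$. Since $e^{-1}\le m_j\le e^B$, there is $j\le B+1$ with $m_{j+1}\le e\,m_j$.

For $f$ in the ball of radius $j\rho$, the scaled denominator of $q_f$ is at most $m_{j+1}+e^{B-\tau\rho^2/2}\le(e+1)m_j$. So the $q_f$ in this ball sum to at least $1/4$. The balls for different $f_0$ are disjoint, because their radii are less than $B^{-5}/2$.

\smallskip\noindent\emph{Step 2: a guessing game.}
For a given $f$, draw $\eta$ uniformly. Put each $i$ into a set $R$ independently with probability $\sigma_i=\sigma(1-l_{f,i}\eta_i)$. A decoder, who does not know $f$, receives $\zeta=\eta^R$ and repeats the following step. It samples $g$ with probability
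\[
\pi(g\mid\zeta)\ \propto\ \exp\big(g(\zeta)/16-\tau\|l_g\|^2\big).
\]
With probability $1/2$ it outputs $g$ and stops. Otherwise it flips a uniformly random coordinate of $\zeta$ in $J_g$. The \emph{score} is $(4\sigma)^{-j}$ if the decoder outputs $f$ after exactly $j$ flips, and these flips were at distinct elements of $R$. Otherwise the score is $0$. Let $s_f$ be the expected score.

We show that $\sum_fs_f\le e^2$. The point $\eta^R$ has density $\mu_f(\zeta)=\prod_i(1+2\sigma l_{f,i}\zeta_i)$ with respect to the uniform distribution. Given $\eta^R$, the events $i\in R$ are independent, each of probability at most $4\sigma$, and the decoder has no further information about them. So $s_f$ is at most the probability of the output $f$. As the decoder is the same for all $f$, we get, for uniform $\zeta$,
\[
\sum_fs_f\le\E\max_f\mu_f(\zeta)\le\Big(\sum_f\E\,e^{2\sigma B\,l_f\T\zeta}\Big)^{1/B}\le e^{1+2\sigma^2BM}\le e^2 .
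\]

\noindent\emph{Step 3: the functions $p_g$ do not lower the score.}
Fix $f$ and $\eta$, and let $V(R)$ be the expected score given $R$. Let $\tilde\pi(R)$ be the value that $\pi(f\mid\eta^R)$ would have if each $g(\eta^R)$ were replaced by $p_g(\eta)+l_g\T\eta^R$. We claim that
\begin{equation}\label{eq:V}
V(R)\ge\tilde\pi(R)/4\qquad\text{whenever }R\cap J_f=\emptyset .
\end{equation}
We use induction on $|R|$. The replacement does not affect any $g$ with $J_g\cap R=\emptyset$. If these $g$ have total probability at least $1/2$ under $\pi(\cdot\mid\eta^R)$, then $\pi(f\mid\eta^R)\ge\tilde\pi(R)/2$, and stopping at once gives~\eqref{eq:V}. This covers $R=\emptyset$.

Otherwise the first step flips an element of $R$ with probability at least $1/(4k)$. Removing one element from $R$ changes $\tilde\pi$ by a factor of at most $e^{1/4}$. Hence
\[
V(R)\ge\frac1{16k\sigma}\min_{i\in R}V(R\setminus\{i\})\ge\frac{e^{-1/4}}{16k\sigma}\cdot\frac{\tilde\pi(R)}4\ge\frac{\tilde\pi(R)}4 .
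\]

\noindent\emph{Step 4: the score dominates $q_f$.}
Call $\eta$ \emph{balanced} if $|l_g\T\eta|\le M/(4\tau)$ for all $g$. This fails with probability at most $2e^{B-B^{22}/32}\le e^{-B}$. Fix a balanced $\eta$ and functions $f,g$. Put $d=l_g-l_f$ and $X_i=-d_i\eta_i/8$. Since $|X_i|\le1$,
\[
\ln\E_R\exp\Big(\sum_{i\in R}X_i\Big)\le\sum_i\sigma_i(X_i+X_i^2)
\le\frac{2\tau}M\big(l_f\T d-d\T\eta\big)+\frac\tau2\|d\|^2
\le\frac{2\tau}Ml_f\T d+1+\frac\tau2\|d\|^2 .
\]
Using $\|l_g\|^2-\|l_f\|^2=\frac2Ml_f\T d+\|d\|^2$, we obtain
\[
\E_R\frac1{\tilde\pi(R)}=\sum_g\E_R\exp\Big(\frac{g(\eta)-f(\eta)}{16}-\tau\|l_g\|^2+\tau\|l_f\|^2+\sum_{i\in R}X_i\Big)\le\frac e{q_f(\eta)} ,
\]
where $d$ and the $X_i$ depend on $g$. By Markov's inequality, $\tilde\pi(R)\ge q_f(\eta)/(2e)$ with probability at least $1/2$. The set $R$ meets $J_f$ with probability at most $2k\sigma\le1/4$. So~\eqref{eq:V} gives $\E_RV(R)\ge q_f(\eta)/(32e)$.

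Points that are not balanced contribute at most $1$ to $\E K$. Steps 1 and 2 now yield $\E K\le1+128e\sum_fs_f\le1+128e^3\le2^{12}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:structure}]
There are at most $2^{64I\Lambda^3}$ lists $\LL$ of length at most $32I\Lambda^2$. Fix one of them, and put
\[
J_f=\{i\notin Q(\LL):|a_{f,i}|>4B\},\qquad \A_\LL=\{f\in\A:|J_f|\le8M^{2/3}\}.
\]
For $f\in\A_\LL$, let $l_f\in[-1,1]^M$ be $a_f/(4B)$ with the entries in $Q(\LL)\cup J_f$ replaced by zero. Put $D=70I\Lambda^3$. We bound the probabilities of two events.

The first is that, for some $f\notin\A_\LL$, fewer than a quarter of the $i\in J_f$ have $a_{f,i}\eta_i<0$. By Hoeffding's inequality, it has probability at most $2^\Lambda\exp(-M^{2/3})$.

The second is that $f(\eta)\le B$ for all $f$, and that there are $f_1,\dots,f_D\in\A_\LL$ with $f_j(\eta)\ge-B$ such that each $l_{f_j}$ has distance more than $1/(4B^3)$ from the span of its predecessors. Condition on the coordinates in $Q(\LL)$. Substitute their values into all functions, and keep these coordinates as dummy variables. We apply Lemma~\ref{lem:pack} to the functions
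\[
\frac{g_1+\dots+g_D}{4BD}\qquad(g_1,\dots,g_D\in\A_\LL),
\]
with the vectors $(l_{g_1}+\dots+l_{g_D})/D$. There are at most $2^{\Lambda D}\le e^B$ of them, and the remaining part of each depends on at most $8DM^{2/3}\le M^{0.7}$ coordinates.

If the second event occurs, consider the $2^{D-1}$ choices with $g_j\in\{f_1,f_j\}$ for all $j$. Their values are within $1$ of the maximum. Looking at the last index at which two choices differ shows that their vectors have distance at least $1/(4B^3D)\ge B^{-5}$. So $K(\eta)\ge2^{D-1}$, and the second event has probability at most $2^{13-D}$.

By a union bound, with probability at least $1-2^{-I}$, neither event occurs for any $\LL$ and the conclusion of Lemma~\ref{lem:cover} holds. Assume this, suppose that (a) fails, and take $\LL$ from Lemma~\ref{lem:cover}. If $f(\eta)\ge-B$, then every $i\in J_f$ with $a_{f,i}\eta_i<0$ is sensitive. There are at most $2M^{2/3}$ such indices, so $f\in\A_\LL$.

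Choose a maximal sequence $f_1,\dots,f_j$ with the properties in the second event. Then $j<D$. Let $\LL'$ be $\LL$ extended by this sequence, so that $\LL'$ has length at most $I\Lambda^4$. By maximality, every $f$ with $f(\eta)\ge-B$ has coefficients $\lambda_1,\dots,\lambda_j$ with $\|l_f-\sum_k\lambda_kl_{f_k}\|\le1/(4B^3)$. At most $M/B^2$ entries of this difference exceed $1/(4B^2)$ in absolute value. Since $J_{f_k}\subseteq Q_{f_k}$, the difference equals $(a_f-\sum_k\lambda_ka_{f_k})/(4B)$ outside $Q(\LL')\cup J_f$. Finally, $M/B^2+8M^{2/3}\le M/B$, so $\LL'$ explains $f$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:CNF}}

\begin{proof}
Consider a dag of size $S$ and weight at most $W=N^c$ for $F_\ell$. Let $M=\nu m=\nu^{100}$ be the number of variables $w_{j,k}$, so that $B=\nu^2$. For an inequality $f$, let $a_f\in\Z^M$ be its vector of coefficients on these variables. Put
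\[
\Lambda=\lceil\log(4S(2MW+1))\rceil,\qquad \Delta_i=WB^{-i},\qquad h_i=\Lambda^{10(i+1)},\qquad R=\lceil51c\rceil+1,\qquad h=h_{R+2}.
\]
Then $\nu\Delta_R<1/2$, $h\le\Lambda^{560c}$, and $\Lambda\le\log S+(c+2)\log N$. Since $N=\ell^{O(1)}$, it suffices to prove $h>\ell^{\kappa/2}$. Assume instead that $h\le\ell^{\kappa/2}$. We construct protocols as in Lemma~\ref{lem:sim}. These give a triangle-dag with $SN2^{O(h)}=2^{O(h)}$ nodes, contrary to Lemma~\ref{lem:H}.

\smallskip\noindent\emph{Step 1: records.}
A record describes what a protocol has learned so far. We define all possible records before making any random choice. A \emph{record of level $i$}, for $0\le i\le R$, consists of
\begin{itemize}
\item a node $v$ and a set of \emph{candidates} in $\Gamma_v$;
\item a list of \emph{evaluated} inequalities $g\in\Gamma_v$, each with a proposed value for $a_g\T w$;
\item a set $Q$ of positions in $[\nu]\times[m]$, and a \emph{residual} $r_f\in\R^M$ for each candidate $f$.
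\end{itemize}
We maintain two properties. First, $a_f-r_f$ lies in the span of the vectors $a_g$ of the evaluated inequalities. Second, the set $Q_f=\{p:|r_{f,p}|>\Delta_i\}$ has at most $2M/B$ elements outside $Q$.

Each node $v$ has one record of level $0$. In it, nothing is evaluated, all $f\in\Gamma_v$ are candidates, $r_f=a_f$, and $Q=\emptyset$.

In a record of level $i<R$, a list $\LL$ of candidates \emph{settles} a candidate $f$ if there is a vector $a$ in the span of $\{r_g:g\in\LL\}$ such that, outside $\bigcup_{g\in\LL}Q_g$, at most $2M/B$ entries of $r_f-a$ exceed $\Delta_{i+1}$ in absolute value. Extending a list preserves this property.

The record has one \emph{successor} of level $i+1$ for each list $\LL$ of at most $h_i\Lambda^7$ candidates and each choice of integers in $[-MW,MW]$ as their proposed values. In the successor, $\LL$ is appended to the evaluated inequalities, and $\bigcup_{g\in\LL}Q_g$ is added to $Q$. The new candidates are those settled by $\LL$, with residuals $r_f-a$ for a fixed choice of $a$. Both properties are preserved.

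A record of level $i$ has at most $2^{h_i\Lambda^8}$ successors. By induction, there are at most $2^{h_i}$ records of level $i$. Fewer than $h$ inequalities are evaluated in any record, and each added at most $2M/B$ positions to $Q$. Hence $|Q_f|\le2hM/B$ for every candidate.

\smallskip\noindent\emph{Step 2: the restriction.}
Choose $k_1,\dots,k_\nu\in[m]$ and $\eta\in\{\pm1\}^M$ uniformly, and choose $(\varphi,\omega)$ as in Section~\ref{sec:results}, all independently. Define $\xi(z)=(s,w(z))$ as follows. Set $s_{j,k}=1$ exactly if $k\ge k_j$, so that the selected positions are the $(j,k_j)$. Put $w_{j,k_j}(z)=t_j(z)$, and $w_p(z)=(1+\eta_p)/2$ for each unselected position $p$. By~\eqref{eq:viol}, every inequality of $F_\ell$ is $1$-guarded on the set of all inputs.

For a candidate $f$ of a record, let $K_f=\{j:(j,k_j)\in Q_f\}$. Its size is a sum of independent indicators with mean $|Q_f|/m\le2h/\nu\le1/2$. So $|K_f|\ge h$ has probability at most $2^{-h}$. There are at most $(R+1)2^{h_R+\Lambda}$ pairs of a record and a candidate. We can therefore fix $k_1,\dots,k_\nu$ such that $|K_f|\le h$ for all of them.

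An input $z$ \emph{matches} a record if $a_g\T w(z)$ has the proposed value for every evaluated $g$. For such $z$ and each candidate $f$, we have $f(\xi(z))=r_f\T w(z)+b_f$. The constant $b_f$ is determined by $f$, the record and $s$.

An \emph{item} of the record is a pair $(f,\theta)$ of a candidate $f$ and some $\theta\in\{0,1\}^{K_f}$. Its term says that $t_j=\theta_j$ for all $j\in K_f$, and we call the item alive or active if its term is. Its \emph{estimate} is
\[
E(f,\theta)=b_f+\sum_{j\in K_f}r_{f,(j,k_j)}\,\theta_j+\sum_{p\text{ unselected}}r_{f,p}\,\frac{1+\eta_p}2 .
\]
If $z$ matches a record of level $i$ and $t(z)$ satisfies the term of the item, then
\begin{equation}\label{eq:est}
|f(\xi(z))-E(f,\theta)|\le\nu\Delta_i .
\end{equation}

For $i<R$, call an item \emph{positive} if $E(f,\theta)>B\Delta_i/2$, \emph{negative} if $E(f,\theta)<-B\Delta_i/2$, and \emph{undecided} otherwise. For $i=R$, call it positive if $E(f,\theta)>1/2$ and negative otherwise. In the situation of~\eqref{eq:est}, a positive item gives $f(\xi(z))>0$ and a negative item gives $f(\xi(z))\le0$. For $i<R$ this holds because $\nu\le B/2$. For $i=R$ it holds because $\nu\Delta_R<1/2$ and $f(\xi(z))$ is an integer.

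\smallskip\noindent\emph{Step 3: a decision tree for each record.}
The players will have to find a list that settles the undecided items without inspecting all of them. For this we use the halving idea from learning theory~\cite{Lit}. In a record of level $i<R$, let $\HH_0$ be the set of all lists of at most $h_i\Lambda^6$ candidates. A \emph{chain} is a sequence $(f_1,\theta_1),\dots,(f_q,\theta_q)$ of undecided items such that the sets
\[
\HH_j=\{\LL\in\HH_{j-1}:\LL\text{ settles }f_j\}
\]
satisfy $|\HH_j|<|\HH_{j-1}|/2$ for all $j\in[q]$. A chain has length at most $\log|\HH_0|+1\le h$. Its term is the conjunction of the terms of its items, and has at most $h^2\le\ell$ literals. At level $R$, the only chain is the empty one.

For each record, list first the terms of its positive items, and then the terms of its chains in order of decreasing chain length. This list does not depend on $(\varphi,\omega)$. Apply Lemma~\ref{lem:switch} with $d=2h_i$ to each record of level $i$. With probability at least $1-\sum_i2^{-h_i}>3/4$, every record obtains a decision tree with at most $8h_i$ queries.

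\smallskip\noindent\emph{Step 4: applying the Structure Lemma.}
We claim that, with probability more than $3/4$, the following holds for every record of level $i<R$ and every view with at most $8h_i$ vertices:
\begin{equation}\label{eq:good}
\begin{minipage}{0.82\linewidth}
If no positive item is active, then some list in $\HH_0$ settles $f$ for all active undecided items $(f,\theta)$.
\end{minipage}
\end{equation}
Fix $(\varphi,\omega)$, the record and the view. The set of active items does not depend on $\eta$, and it contains at most one item per candidate. Apply Lemma~\ref{lem:structure} to the functions $\eta\mapsto2E(f,\theta)/\Delta_i$ of the active items, with $I=h_i\Lambda^2$. Its hypotheses hold, since $\Lambda\ge\log M$ and $I\Lambda^5\le h\le B$.

The coefficient vector of such a function is $r_f/\Delta_i$ with the $\nu$ selected entries replaced by zero. Since $\nu\le M/B$, a list that explains the function settles $f$. Hence~\eqref{eq:good} fails with probability at most $2^{-h_i\Lambda^2}$. There are at most $2^{h_i}$ records of level $i$ and at most $(64\ell+1)^{8h_i}\le2^{8h_i\Lambda}$ views, so a union bound proves the claim.

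Fix $\eta$ and $(\varphi,\omega)$ for which the conclusions of Steps 3 and 4 both hold.

\smallskip\noindent\emph{Step 5: the protocol.}
The protocol for $v$ starts with the record of level $0$. It maintains that the input matches the current record, and that all members of $\Gamma_v$ that are no longer candidates are $h$-guarded on the current rectangle. In a record of level $i$, the players follow its decision tree, using at most $48h_i$ bits.

If they find a violated vertex, they stop. The cell is inside, with that vertex as the guard of every inequality. Otherwise they obtain a view under which the first alive term is active. If this term belongs to a positive item, they stop, and the cell is outside.

In the remaining case, the term belongs to a chain $(f_1,\theta_1),\dots,(f_q,\theta_q)$. No positive item and no longer chain is alive. For a candidate $f$, take the owners of the variables $t_j$ with $j\in K_f$ as its guards. Let $z$ be an input in the current rectangle that satisfies these guards, and let $\theta=(t_j(z))_{j\in K_f}$. Then $z$ is a witness for $(f,\theta)$, so this item is not positive. If $i=R$, it is negative. Thus all candidates are $h$-guarded, and the players stop in an inside cell.

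Now let $i<R$. Suppose that fewer than half of the lists in $\HH_q$ settle $f$. If the item $(f,\theta)$ above were undecided, appending it would give a longer chain with witness $z$. So it is negative. Hence every such candidate $f$ is $h$-guarded on the current rectangle.

All items of the chain are active, so $\HH_q\neq\emptyset$ by~\eqref{eq:good}. Draw $\Lambda$ lists from $\HH_q$ at random. A candidate that is settled by at least half of $\HH_q$ is settled by none of them with probability at most $2^{-\Lambda}<1/S$. So there is a concatenation $\LL$ of $\Lambda$ such lists that settles all these candidates. It has length at most $h_i\Lambda^7$, and we fix it in advance for each leaf of the tree.

For each $g\in\LL$, the number $a_g\T w(z)$ is the sum of two integers in $[-MW,MW]$, one known to each player. They exchange these with at most $2\Lambda$ bits and pass to the corresponding successor. This preserves both invariants.

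Level $i$ costs at most $48h_i+2h_i\Lambda^8\le h_{i+1}$ bits, so the protocol uses at most $h$ bits in total. Lemma~\ref{lem:sim} now gives the desired contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ILP}}

\begin{proof}
Suppose that $P_\ell$ has a dag of size $S\le2^{\ell^{\kappa/2}}$, and put $d=\lceil\log S\rceil+3$. Choose $s\in\{0,1\}^\nu$ uniformly, and call the variables $w_{j,s_j}$ selected. Substitute $t_j\in\{0,1\}$ for $w_{j,s_j}$. Give each unselected copy an independent uniform value in $\{0,\dots,2^\ell\}$.

Let $f$ be an inequality of the dag. Order the variables $w_{j,k}$ by decreasing absolute value of their coefficients in $f$. The first $d$ are all selected with probability at most $2^{-d}$. Otherwise, let $w^*$ be the first unselected variable and $a$ its coefficient. Fewer than $d$ variables precede it. We claim that, except with probability $2^{-d}$, these variables determine whether $f\le0$ holds.

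This is clear if $a=0$. If $a\ne0$, the selected variables after $w^*$ change $f$ by at most $\nu|a|$. Fix values for the variables before $w^*$ and for all other unselected variables. Then the later selected variables can affect the truth of $f\le0$ for at most $2\nu+1$ values of $w^*$. So the claim fails with probability at most $2^d(2\nu+1)2^{-\ell}\le2^{-d}$.

Since $2S2^{-d}<1$, we can fix the random choices so that the truth of every inequality of the dag depends on fewer than $d$ of the $t_j$. For each node $v$ and each $f\in\Gamma_v$, list the assignments to these variables that falsify $f$, written as terms. End the list of $v$ with the empty term. By Lemma~\ref{lem:switch}, some $(\varphi,\omega)$ gives a decision tree with at most $4d$ queries for every node. Define $\xi(z)$ by substituting $t=t(z)$.

Each tree is a protocol with at most $24d$ bits. A cell with a violated vertex is inside. A cell whose first alive term falsifies an inequality is outside. In any other cell no falsifying term is alive, so every $f\in\Gamma_v$ is guarded by the owners of its fewer than $d$ relevant variables.

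It remains to check the constraints of $P_\ell$. The bounds on the variables, including $w_{j,k}\le1+2^\ell\off_{j,k}$, hold at every $\xi(z)$. In~\eqref{eq:ILP}, an unselected copy contributes at least $1$ and a selected copy at least $0$. If all copies are selected, the constraint is a clause of $\Psi$ evaluated at $t(z)$, which is $1$-guarded by~\eqref{eq:viol}.

Lemma~\ref{lem:sim} therefore gives a triangle-dag with $2^{O(\ell^{\kappa/2})}$ nodes, contrary to Lemma~\ref{lem:H}. Hence $S>2^{\ell^{\kappa/2}}=2^{L^{\Omega(1)}}$.
\end{proof}

\end{document}
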